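\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\rob}{\mathfrak r_d}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\osc}{osc}

\title[The Poisson ansatz for the distance cost]
{On the Poisson ansatz in the random matching problem with distance and concave costs}
\author{Claude}
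\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the optimal matching of two samples of $n$ uniform points on the flat torus of dimension
$d\ge3$, with cost $|x-y|^p$, where $0<p\le1$ and $d+2p>4$. We prove that the expected cost is
$\beta n^{1-p/d}+(\kappa\rob+o(1))n^{(2-p)/d}$, where $\rob$ is the Robin constant of the torus and
$\kappa>0$ is an effective resistivity. This confirms the finite-size exponent predicted by Caracciolo,
Lucibello, Parisi and Sicuro, in particular for the classical Euclidean cost $p=1$. We also show that the
Kantorovich potential is asymptotic to a multiple of the solution of a linear Poisson problem. The
condition $d+2p>4$ is necessary for this last statement.

The proof combines a new bound on the length of the edges, obtained from translation invariance, with
homogenization of the network of Laguerre cells.
\end{abstract}
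\maketitle

\section{Introduction}\label{sec:intro}
Take two independent samples $X_1,\dots,X_n$ and $Y_1,\dots,Y_n$ from the uniform law on
$\T=\R^d/\Z^d$, and write $|x-y|$ for the distance on $\T$. The random bipartite matching problem asks
for the behavior of
\[
 M_n=\min_{\sigma\in S_n}\sum_{i=1}^n|X_i-Y_{\sigma(i)}|^p
\]
and of the optimizer. Its original form is the case $p=1$, where $M_n$ is the total length of the
matching. We describe the optimizer through the following function.

\begin{definition}[Matching potential]
Let $\Psi_n(y)$ be the value taken by $M_n$ when $Y_n$ is replaced by $y$, minus its average over
$y\in\T$.
\end{definition}

This is a Kantorovich potential for the problem. The partner $T(y)$ of $y$ is characterized by
$\Psi_n(y)-\Psi_n(T(y))=|y-T(y)|^p$ when $p\le1$. For $p=1$, the unit vector $-\nabla\Psi_n(y)$ points
from $y$ to its partner.

For $d\ge3$ the leading order $\E M_n\sim\beta n^{1-p/d}$ is the subject of
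\cite{DY,BM,BB,GT}. These proofs cut the domain into cubes, and do not identify a second term.
Caracciolo, Lucibello, Parisi and Sicuro \cite{CLPS} proposed a finer description. For $p=2$ they
replaced the Monge--Amp\`ere equation with a Poisson equation and predicted a correction of relative
order $n^{-(d-2)/d}$. They also argued, with numerical support, that this exponent is the same for other
values of $p$.

For the quadratic cost their ansatz has led to many theorems. In dimension two it gives the leading
constant \cite{AST}, the optimal map \cite{AGT}, and the constant term \cite{Xu}. It also gives the
fluctuations of the displacement \cite{GH} and of the cost \cite{FM} in low dimension; see \cite{Feng} for
$d\ge5$. For other costs, the leading constant in the plane is found in \cite{AGGT}, and moments of the
displacement are bounded up to logarithms in \cite{GKT} for $p\ge2$, $d\ge3$.

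When $p\le1$ there is no elliptic equation to linearize. Between smooth densities the cost is a norm of
their difference, so it is not quadratic at any order. Optimality alone also gives no regularity: a single
long edge can pass through a region where all other edges are short. If a Poisson equation governs the
problem, it has to be produced by the randomness.

Here is why one may expect this. A weak current $j$ can be sent through a random matching by changing
partners along those alternating paths that are nearly free. This should cost $\frac\kappa2|j|^2$ per
unit volume, as in a conductor of resistivity $\kappa$. Let $g$ be the mean-zero solution of
$-\Delta g=\delta_0-1$ on $\T$. Define the Robin constant $\rob$ by
$g(x)=c_d|x|^{2-d}+\rob+o(1)$ as $x\to0$, and set
\begin{align*}
 f_n&=\sum_{j<n}g(\cdot-Y_j)-\sum_{i\le n}g(\cdot-X_i),\\
 Q_n&=\sum_{i<j}\big(g(X_i-X_j)+g(Y_i-Y_j)\big)-\sum_{i,j}g(X_i-Y_j).
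\end{align*}
The renormalized Coulomb energy of the two samples is $n\rob+Q_n$. The picture therefore suggests
$M_n\approx\beta n^{1-p/d}+\kappa n^{(2-p)/d}(\rob+Q_n/n)$, with $\Psi_n$ proportional to $f_n$.

We prove this under the standing assumption
\begin{equation}\label{eq:range}
 d\ge3,\qquad 0<p\le1,\qquad d+2p>4 .
\end{equation}
The last condition excludes only $d=3$, $p\le\frac12$.

\begin{theorem}\label{thm:mean}
There are constants $\beta,\kappa\in(0,\infty)$, depending on $d$ and $p$, such that
\[
 \E M_n=\beta\,n^{1-p/d}+\kappa\,\rob\,n^{(2-p)/d}+o\big(n^{(2-p)/d}\big).
\]
In particular the expected length of the shortest matching is
$\beta n^{1-1/d}+\kappa\rob n^{1/d}+o(n^{1/d})$ in every dimension $d\ge3$.
\end{theorem}

\begin{theorem}\label{thm:potential}
With the same $\kappa$, for every bounded $\phi:\T\to\R$,
\[
 \lim_{n\to\infty}\frac1n\,\E\Big|\int_\T\phi\,\big(n^{1-(2-p)/d}\Psi_n-\kappa f_n\big)\Big|^2=0 .
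\]
If $d=3$, then moreover $\E\|n^{(1+p)/3}\Psi_n-\kappa f_n\|_{L^2(\T)}^2=o(n)$.
\end{theorem}

The variable $n^{-1/2}\int\phi f_n$ has a Gaussian limit, which is nondegenerate unless $\phi$ is constant.
So the error is small compared with either term.

\begin{corollary}\label{cor:law}
If $d=3$, then $n^{-(2-p)/3}(M_n-\E M_n)-\kappa Q_n/n\to0$ in $L^2$. Hence
$n^{-(2-p)/3}(M_n-\E M_n)$ converges in law to
\[
 \kappa\sum_{k\in(\Z^3\setminus\{0\})/\pm}\frac{E_k-1}{2\pi^2|k|^2},
\]
where the $E_k$ are independent exponential variables of mean one.
\end{corollary}

\begin{remark}
The number $4\pi^2\rob$ is the value at $s=1$ of the Epstein zeta function $\sum_{k\ne0}|k|^{-2s}$. With
$\vartheta(t)=\sum_{k\in\Z}e^{-\pi k^2t}$, Poisson summation gives
\[
 4\pi\rob=\int_1^\infty(\vartheta^d-1)(1+t^{d/2-2})\,dt-\frac d{d-2}.
\]
This is strictly increasing in $d$, so it can vanish in at most one dimension. One has
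$\mathfrak r_3\approx-0.2258$ and $\mathfrak r_4=-2\log2/\pi^2$.
\end{remark}

\begin{remark}
The condition $d+2p>4$ is necessary for Theorem~\ref{thm:potential} and Corollary~\ref{cor:law}. Let $d=3$
and $p\le\frac12$. Since $|\Psi_n|\le1$, we have $n^{(1+p)/3}|\Psi_n|\le\sqrt n$, which rules out a Gaussian
limit on the scale $\sqrt n$. Also $(M_n-\E M_n)/\sqrt n$ is uniformly subgaussian by the bounded
differences inequality, while the law in the corollary is not. We make no claim about the second term of
$\E M_n$ in this range. We do not treat $p>1$, and our proof gives neither a closed formula for $\kappa$
nor a rate for the error terms.
\end{remark}

We now describe the proof. An identity of Xu \cite{Xu} replaces one sample by the Lebesgue measure and gives
exponential masses to the other. The second derivative of this semi-discrete cost in the masses is the
Green function of an electrical network on the Laguerre cells. This network is standard in numerical
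transport \cite{KMT}, and Feng \cite{Feng} used it for the quadratic matching problem.
Section~\ref{sec:diagrams} collects its properties for our costs.

The main new step is in Section~\ref{sec:edges}, where we show that all edges are short. The potential
changes little when the points make random jumps with a Cauchy-like law. By translation invariance,
averaging over these jumps destroys the high frequencies of the potential. So those frequencies must have
been small from the start. In Section~\ref{sec:stability} a stability estimate turns this into a local
limit with moments of all orders. In Section~\ref{sec:green} we prove that the Green function converges
to $\kappa g$. Finally, in Section~\ref{sec:matching}, we compare $n$ points with $2^dn$ points by making
the larger sample periodic, one orbit at a time. No cut is made, so no boundary error appears.

\subsection{Notation for constants}
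Constants $c,C$ and those hidden in $\lesssim$ and $\asymp$ depend only on $d$ and $p$, unless a subscript
says otherwise. We work on $\T_L=\R^d/L\Z^d$ with $L$ large and about $L^d$ points, and identify objects
on $\T_L$ with periodic objects on $\R^d$. We fix a smooth radial probability density $\varphi$ supported
in the unit ball $B_1$ and write $\bar u=\varphi*u$.

An event is \emph{overwhelming} if it fails with probability at most $C_kL^{-k}$ for every $k$. We write
$Z\prec A$ if $\{|Z|\le L^\eps A\}$ is overwhelming for each $\eps>0$. All variables to which we apply this
have moments growing at most polynomially in $L$, and $A\ge L^{-C}$. So $Z\prec A$ is equivalent to
$\|Z\|_{L^q(\P)}\le C_{q,\eps}L^\eps A$ for all $q,\eps$ and large $L$.

\section{Laguerre diagrams for a metric cost}\label{sec:diagrams}
\begin{definition}
A \emph{diagram} is a locally finite set of distinct sites $x_i\in\R^d$ with weights $w_i\in\R$. Writing
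$c_i(y)=|y-x_i|^p$, we require that $c_i-w_i\to\infty$ locally uniformly as $i\to\infty$, and that every cell
\[
 V_i=\{c_i-w_i<c_j-w_j\text{ for all }j\ne i\}
\]
be bounded and nonempty. The potential is $\psi=\min_i(c_i-w_i)$, and the map $T$ equals $x_i$ on $V_i$. The
radius of $V_i$ is $\sup_{V_i}|y-x_i|$. The facet $\Sigma_{ij}$ is the set where exactly $i$ and $j$ attain
the minimum.
\end{definition}

\begin{lemma}\label{lem:geometry}
In any diagram the following hold.
\begin{enumerate}
\item $x_i\in V_i$, and $|\psi(y)-\psi(y')|\le|y-y'|^p$, with equality if $y'=T(y)$.
\item The set $\{c_i-w_i=c_j-w_j\}$ is a smooth hypersurface on which $\nabla c_i\ne\nabla c_j$. The set where
three of the functions $c_i-w_i$ agree is $\cH^{d-1}$-negligible.
\item For $R\ge1$ and any interval $I$,
\[
 \big|B(x_i,R)\cap B(x_j,R)\cap\{c_i-c_j\in I\}\big|\lesssim R^{d+1}|I|/|x_i-x_j| .
\]
\end{enumerate}
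\end{lemma}
\begin{proof}
The cost is a metric. Using any point of $V_i$ we get $w_j-w_i<|x_i-x_j|^p$ for $j\neq i$, and (1) follows.

The same strict inequality shows that the first set in (2) avoids $x_i$ and $x_j$. For $p=1$ it also avoids
the two half-lines where $\nabla c_i=\nabla c_j$. For $p<1$ the map $z\mapsto|z|^{p-2}z$ is injective. This
proves the first claim. Near a point $y$ where three gradients are not aligned, the triple tie set has
codimension two. If they are aligned, then $y$ and the three sites are coplanar. If the sites span a plane,
the hypersurface meets that plane in a curve. If the sites lie on a line, then so does $y$. Indeed,
$z\mapsto|z|^{p-2}z$ sends a line avoiding the origin to the strictly convex curve with polar equation
$\rho=C\cos^{1-p}\theta$. As $d\ge3$, all these sets are negligible.

For (3), let $r=|y-x_i|$ and $r'=|y-x_j|$, and let $\rho\le R$ be the distance from $y$ to the line through
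the sites. After integrating over rotations about that line, the volume element is
$C\rho^{d-3}rr'\,dr\,dr'/|x_i-x_j|$. For fixed $r'$, the admissible $r$ fill a length $\lesssim R^{1-p}|I|$.
\end{proof}

We identify a function $u$ on the sites with the function equal to $u_i$ on $V_i$. Define
\begin{gather*}
 a_{ij}=\int_{\Sigma_{ij}}\frac{d\cH^{d-1}}{|\nabla c_i-\nabla c_j|},\qquad
 (\cL u)_i=\frac1{|V_i|}\sum_ja_{ij}(u_i-u_j),\\
 \cE_A(u)=\sum_{\{i,j\}}\int_{\Sigma_{ij}\cap A}\frac{(u_i-u_j)^2}{|\nabla c_i-\nabla c_j|}\,d\cH^{d-1}.
\end{gather*}
Two cells are adjacent if $a_{ij}>0$. We write $\cE$ for the total energy, taken over one period in the
periodic case, so that $\cE(u,v)=\int v\,\cL u$. By (2), the implicit function theorem and dominated
convergence, $a_{ij}$ is a continuous function of the finitely many sites and weights involved. The coarea
formula then gives $\partial|V_i|/\partial w_j=-a_{ij}$, as in \cite{KMT}. By (3), if both cells have radius
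less than $R\ge1$, then
\begin{equation}\label{eq:upper}
 a_{ij}|x_i-x_j|^2\lesssim R^{d+2}.
\end{equation}

The next lemma bounds the energy from below without any information on the shape of the cells. For the
quadratic cost, inequalities of this kind express the strong concavity of the dual problem \cite{DM}. Set
\[
 N(y)=1+\#\{i:|x_i-y|<6\},\qquad \delta(y)=\min\big(1,\min_i|y-x_i|\big).
\]

\begin{lemma}\label{lem:poincare}
For every function $u$ on the sites and every $y$,
\[
 |\nabla\bar u(y)|^2+\int_{B(y,1)}|u-\bar u(y)|^2\lesssim N(y)^2\,\cE_{B(y,3)}(u).
\]
\end{lemma}
\begin{proof}
Write $N=N(y)$ and $e=\cE_{B(y,3)}(u)$. Inside the cells, $|\nabla\psi|\le\delta^{p-1}$ and
$|\nabla^2\psi|\lesssim\delta^{p-2}$. The singular part of $-\Delta\psi$ is the positive measure $\nu$ with
density $|\nabla c_i-\nabla c_j|$ on $\Sigma_{ij}$. Let $z\in B(y,1)$ and $t\le2$. Testing $\Delta\psi$ with a
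cutoff and using the H\"older bound on $\psi$, we get $\nu(B(z,t))\lesssim Nt^{d+p-2}$. By Cauchy--Schwarz,
\[
 |Du|(B(z,t))^2\lesssim Nt^{d+p-2}e .
\]
This bounds $\nabla\bar u(y)$. Let $B_z=B(z,\delta(z)/4)$. The Poincar\'e inequality in $BV$, summed over
dyadic radii, also gives
\begin{equation}\label{eq:chain}
 \Big|\fint_{B_z}u-\bar u(y)\Big|^2\lesssim N\delta(z)^{p-d}e .
\end{equation}

Consider a segment in $B_z$ with direction $\theta$. The derivative of $\psi$ along it jumps only downwards, so
the sizes $|(\nabla c_i-\nabla c_j)\cdot\theta|$ of the jumps add up to at most $C\delta(z)^{p-1}$. For almost
every segment, the squared increment of $u$ is therefore at most
\[
 C\delta(z)^{p-1}\sum_{\text{crossings}}\frac{(u_i-u_j)^2}{|(\nabla c_i-\nabla c_j)\cdot\theta|}.
\]
Integrate over parallel segments. The area formula produces the cosine of the angle between $\theta$ and the
normal $\nabla c_i-\nabla c_j$, which cancels the one in the denominator. Hence
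$\int_{B_z}|u-\fint_{B_z}u|^2\lesssim\cE_{B_z}(u)$. Now cover almost all of $B(y,1)$ by balls $B_z$ with
bounded overlap. The claim follows from \eqref{eq:chain}, because $\int_{B(y,2)}\delta^{p-d}\lesssim N$.
\end{proof}

In particular the adjacency graph is connected. Consider a diagram on $\T_L$ and let $N_*=\max N$. The lemma and
the Sobolev inequality for $\bar u$ give
\begin{gather}
 \int|\nabla\bar u|^2+\int|u-\bar u|^2\lesssim N_*^2\,\cE(u),\label{eq:P1}\\
 \int_A\Big|u-\fint_Q\bar u\Big|^2\lesssim N_*^2(1+|A|)\,\cE_{Q+B_5}(u)\label{eq:P2}
\end{gather}
for any cube $Q$, or $Q=\T_L$, and any $A\subset Q$. In particular,
\begin{equation}\label{eq:P3}
 u_i^2\lesssim N_*^2(1+|V_i|^{-1})\,\cE(u)\qquad\text{if }\textstyle\int u=0 .
\end{equation}

Let $\mu=\sum m_i\delta_{x_i}$ be a measure on $\T_L$ with finitely many positive masses, and let
$\varrho=L^{-d}\sum m_i$. Denote by $F(\mu)$ the optimal cost of transporting $\varrho\,dy$ to $\mu$. By
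duality, the optimal map comes from a periodic diagram with $|V_i|=m_i/\varrho$. We normalize its weights by
$\int\psi=0$. They are then unique, since the dual functional is concave and its Hessian $-\varrho\cE$ is
nondegenerate modulo constants. Let $G_i$ be the mean-zero function on the sites with
$\cE(G_i,v)=v_i-\fint v$ for all $v$. The inverse function theorem gives
\begin{equation}\label{eq:derivatives}
 \partial_{m_i}F=w_i,\qquad \partial_{m_i}\psi=-G_i/\varrho,\qquad
 \partial_{m_i}\partial_{m_j}F=G_i(x_j)/\varrho .
\end{equation}
By compactness and uniqueness, $F$ and $\psi$ are continuous when a mass tends to zero.

The link with the bipartite problem is due to Xu \cite[Section 2]{Xu}. We include a short version of his
counting argument.

\begin{proposition}[Xu]\label{prop:xu}
Fix distinct $x_1,\dots,x_n\in\T_L$ and let $y_1,\dots,y_n$ be independent and uniform. Let $D_i$ be the least
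cost of matching $y_1,\dots,y_{n-1}$ to the sites other than $x_i$. Let $\mu=\sum m_i\delta_{x_i}$, with
independent exponential masses of mean one. Then $(-D_i)_i$ has the law of the optimal weights of $\mu$, modulo
constants. The expected cost of matching $y_1,\dots,y_n$ to the sites is $\E F(\mu)$.
\end{proposition}
\begin{proof}
Draw $n-1+k$ uniform points. For a subset $A$ of $n-1$ of them, let $w^A$ be optimal weights for the transport of
unit masses on $A$ to masses $1-1/n$ on the sites. Say that a point is tight with $x_i$ if $i$ minimizes
$c_i-w^A_i$ at that point. Any $j\ge1$ points of $A$ are together tight with more than $j$ sites. By Hall's
theorem, for each $i$ there is a tight matching of $A$ onto the sites other than $x_i$. Tight matchings are
optimal, so $w_i^A=-D_i(A)+\text{const}$.

Let $l(A)$ count the other $k$ points in each cell of $w^A$. Almost surely none of them lies on a tie. By
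tightness again, the least cost of assigning all the points with multiplicities $l(A)+(1,\dots,1)-e_i$ is
$\text{const}-w_i^A$. So $l(A)$ determines $w^A$. It then determines $A$, the set of points that are tight with
several sites. There are as many subsets $A$ as count vectors, so $l$ is a bijection. By exchangeability, $l(A)$
is uniformly distributed for each fixed $A$. Letting $k\to\infty$, the normalized cell volumes are uniform on the
simplex, as is $(m_i/\sum_jm_j)_i$. This proves the first claim.

The point $y_n$ is matched to the site of its cell. All $n$ edges have the same expected cost, and $\sum m_j$ has
mean $n$ and is independent of the normalized masses. The second claim follows.
\end{proof}

\section{Oscillation of the potential and length of the edges}\label{sec:edges}
\begin{definition}
An \emph{orbit} is a set $x+\{0,L/2\}^d\subset\T_L$. A \emph{plain sample} of size $L$ consists of $n_1$ single
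points and $n_2$ orbits, where $|n_1+2^dn_2-L^d|\le2^d$. These $n_1+n_2$ \emph{groups} have independent uniform
positions and independent exponential masses of mean one. All points of an orbit carry the same mass. A
\emph{sample} is a plain sample together with at most $2^d$ deterministic \emph{extra sites}, with masses in
$(0,\log^2L]$.
\end{definition}

All estimates below are uniform over samples. Elementary bounds give $N_*\prec1$, $\max m_i\prec1$ and
$|\varrho-1|\prec L^{-d/2}$. Let $R_*$ be one plus the largest radius of a cell, and let
$\sigma=\max(2-d/2,0)$. By \eqref{eq:range}, $\sigma<p$.

\begin{theorem}\label{thm:edges}
For every sample,
\[
 \sup_{y,y'}\frac{|\psi(y)-\psi(y')|}{(1+|y-y'|)^\sigma}\prec1,\qquad R_*\prec1 .
\]
\end{theorem}

We use a concentration inequality which reflects that a site can be moved freely once its mass is zero.

\begin{lemma}\label{lem:hardy}
Let $\xi_k,\theta_k$ be finitely many independent variables, with $\theta_k$ uniform on $(0,1)$. Let $\Phi$ be a
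bounded function of them which is $C^1$ in each $\theta_k$, and whose limit as $\theta_k\to0$ exists and does not
depend on $\xi_k$. Then, for $q\ge2$ a power of $2$ and $0<\tau<1$,
\[
 \|\Phi-\E\Phi\|_{L^q}^2\le C_{q,\tau}
 \Big\|\sum_k\big(\theta_k(1-\theta_k)\big)^{1-\tau}(\partial_{\theta_k}\Phi)^2\Big\|_{L^{q/2}} .
\]
\end{lemma}
\begin{proof}
For one pair $(\xi,\theta)$, Cauchy--Schwarz bounds $|\Phi(\xi,\theta)-\Phi(\xi,0)|^2$ by
$C_\tau\int_0^1(t(1-t))^{1-\tau}|\partial_t\Phi(\xi,t)|^2dt$. The Efron--Stein inequality gives the case $q=2$.
Applying this case to $|\Phi-\E\Phi|^{q/2}$ and using H\"older's inequality, one passes from $q/2$ to $q$, as in
\cite{AS}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:edges}]
We first treat plain samples. Suppose that $R_*\prec\Lambda=L^b$ for some $b\in(0,1]$, which is true for $b=1$.
Let $1\le s\le L$. Let $\phi$ satisfy $\|\phi\|_{L^1}\le1$ and $\|\phi\|_{L^\infty}\le s^{-d}$, and let its Fourier
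series contain only frequencies $k\in\frac{2\pi}L\Z^d$ with $|k|\ge1/s$. In Steps 1--3 we prove
\begin{equation}\label{eq:band}
 \Phi:=\int\phi\,\psi\prec A_s:=\big(s^{3-d}(s+\Lambda)\big)^{1/2}.
\end{equation}

\emph{Step 1: the derivative of $\Phi$.} By \eqref{eq:derivatives}, $\partial_{m_i}\Phi=-u_i/\varrho$, where
$u=\int_0^\infty v_t\,dt$, $v_t=e^{-t\cL}v_0$, and $v_0$ is the cell average of $\phi$. For mean-zero $v$ and
$r\ge1$, inequality \eqref{eq:P1} implies
\[
 \|v\|_{L^2}^2\lesssim N_*^2r^2\cE(v)+r^{-d}\|v\|_{L^1}^2 .
\]
We have $\|v_t\|_{L^1}\le1$, and $h(t)=\|v_t\|_{L^2}^2$ is at most $s^{-d}$. Following Nash, choose
$r=Ch^{-1/d}$ to get $h'\le-cN_*^{-2}h^{1+2/d}$. Hence $h(t)\lesssim N_*^d(s^2+t)^{-d/2}$. Since
$\cE(\int_t^\infty v)=2\int_t^\infty h$, we obtain, for $r\gtrsim s$,
\begin{equation}\label{eq:nash}
 \cE(u)\prec s^{2-d},\qquad \cE\Big(\int_{r^2}^\infty v_t\,dt\Big)\prec r^{2-d},\qquad
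 \Big\|\int_0^{r^2}v_t\,dt\Big\|_{L^2}^2\prec s^{3-d}r .
\end{equation}
For the last bound we used $(s^2+t)^{-d/4}\le s^{(3-d)/2}t^{-3/4}$.

Partition $\T_L$ into cubes $Q$ of side $r\gtrsim s$. Let $Q^*$ be the concentric cube that is $C$ times larger,
and let $b_Q=\fint_{Q^*}\bar u$. Splitting $u$ at time $r^2$ and using \eqref{eq:P1}, we find
\begin{equation}\label{eq:cubes}
 \sum_Q\int_{Q^*}|u-b_Q|^2\prec s^{3-d}r .
\end{equation}
Moreover, \eqref{eq:P3} bounds $|u_i|$ by a quantity integrable in $m_i$ near $0$. Thus
\begin{equation}\label{eq:insert}
 \text{inserting or deleting a site changes $\Phi$ by }\prec s^{1-d/2}.
\end{equation}
This step is deterministic once $N_*$, $\varrho^{\pm1}$ and the masses are bounded above. Of the condition on the
frequencies of $\phi$, it uses only $\int\phi=0$.

\emph{Step 2: random jumps change $\Phi$ little.} Fix a dyadic $r\in[s,2L]$ and one type of group, single points or
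orbits. Let $\nu$ be the number of groups of that type. Put each of them independently in a set $I$ with
probability $\lambda=s/(4r)$. Move each $i\in I$ by $\xi_i-\xi_i'$, with $\xi_i,\xi_i'$ independent and uniform in
$B_r$. This defines a Markov operator $P_r$ that preserves the law of the sample. We claim that
\begin{equation}\label{eq:jump}
 \Phi-P_r\Phi\prec A_s .
\end{equation}

Fix $\eps>0$. If $\lambda\nu\le L^\eps$, then \eqref{eq:insert} gives the bound $\prec L^\eps A_s$. Otherwise define
$r_1\le L$ by $\lambda\nu(r_1/L)^d=L^\eps$. Take a partition into equal cubes, invariant under half periods, of side
\[
 r'\asymp\min\big(L,\max(r,\Lambda L^\eps,r_1)\big).
\]
For orbits we identify cubes that differ by a half period. Together with $I$, draw a disjoint set $I'$ containing
each group of the chosen type with probability $2\lambda$. Let $\tilde x_i=x_i+\xi_i$ for $i\in I$. With
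overwhelming probability, each cube contains fewer points $\tilde x_i$, $i\in I$, than points $x_j$, $j\in I'$.
On this event we give each $i\in I$ its own partner $j\in I'$ in the cube of $\tilde x_i$, by a rule depending only
on these points. Set $\theta_i=m_i/(m_i+m_j)$.

Condition on $I$, $I'$, the $\tilde x_i$, the positions of the groups outside $I$, the sums $m_i+m_j$ over the pairs,
and the unpaired masses. The variables $\xi_i,\theta_i$ remain independent and uniform, and $\Phi$ does not depend
on $\xi_i$ when $\theta_i=0$. The jump amounts to resampling the $\xi_i$. So it suffices to bound the right side of
Lemma~\ref{lem:hardy}. The factor $\max_i(\theta_i(1-\theta_i))^{-\tau}$ has $L^{1/(2\tau)}$ norm at most
$CL^{2d\tau}$, and $\tau$ is arbitrarily small. It remains to estimate
\[
 S=\sum_{i\in I}\theta_i(1-\theta_i)(\partial_{\theta_i}\Phi)^2 .
\]

For single points the summand is $m_im_j\varrho^{-2}(u_i-u_j)^2$. For orbits, $u_i-u_j$ is replaced by a sum of
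$2^d$ such differences. With overwhelming probability the two cells in each difference lie in a common cube $Q^*$.
Therefore $S$ is bounded, up to a factor $\prec1$, by the sum over the sites in $I\cup I'$ of
\[
 S_i=\sum_{Q:\,V_i\subset Q^*}\int_{V_i}|u-b_Q|^2 .
\]
Suppose first that $r_1\le\max(r,\Lambda L^\eps)$. The $S_i$ are independent of $I$ and $I'$. Their total sum is
$\prec s^{3-d}r'$ by \eqref{eq:cubes}, and their maximum is $\prec s^{2-d}$ by \eqref{eq:P2} and \eqref{eq:nash}.
Chernoff's inequality gives $S\prec\lambda s^{3-d}r'+s^{2-d}\lesssim L^\eps A_s^2$. In the other case
$r'\asymp r_1$, and each $Q^*$ contains $\prec L^\eps$ selected sites. Apply \eqref{eq:P2} to the union of their
cells and sum over $Q$. This gives $S\prec L^\eps s^{2-d}$. As $\eps$ is arbitrary, \eqref{eq:jump} follows.

\emph{Step 3: random jumps average $\Phi$ to zero.} Let $P$ be the product of the operators $P_r$ over all $r$ and
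both types. Keep the masses fixed and expand in Fourier series in the positions $x_j$ of the groups. Then $P$
multiplies $\exp(i\sum k_j\cdot x_j)$ by $\prod_j\Theta(k_j)$, where
\[
 0\le\Theta(k)=\prod_r\Big(1-\frac s{4r}\Big(1-\Big|\fint_{B_r}e^{ik\cdot\xi}d\xi\Big|^2\Big)\Big)
 \le e^{-c\min(1,s|k|)} .
\]
The last inequality follows by keeping one factor with $r\asymp\max(s,1/|k|)$. Translating all sites by $z$ turns
$\Phi$ into $\int\phi(y+z)\psi(y)\,dy$. So the expansion of $\Phi$ contains only terms with $|\sum k_j|\ge1/s$.
It follows that $\|P^J\Phi\|_{L^2}\le e^{-cJ}\|\Phi\|_{L^2}$.

Take $J=\lceil\log^2L\rceil$. Since $|\Phi|\lesssim L$, every $L^q$ norm of $P^J\Phi$ decays faster than any power of
$L$. All the $P_r$ are contractions of $L^q$, so $\|\Phi-P^J\Phi\|_{L^q}\le J\sum\|\Phi-P_r\Phi\|_{L^q}$. Together
with \eqref{eq:jump}, this proves \eqref{eq:band}.

\emph{Step 4: iteration.} Take a Littlewood--Paley decomposition $\psi=\psi_0+\sum_s\psi_s$ over dyadic
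$s\in[1,L]$, where $\psi_s$ has frequencies in $1/s\le|k|\le4/s$. The H\"older bound gives $|\psi_0|\lesssim1$ and
$|\psi_s|\lesssim s^p$. Let $\Lambda_1=\Lambda^{1/(2p+d-3)}$. Then $s^{3-d}\Lambda\le\Lambda_1^{2p}$ for
$s\ge\Lambda_1$. By \eqref{eq:band} and a union bound on a fine grid,
\[
 \|\psi_s\|_{L^\infty}\prec\min(s^p,A_s)\lesssim\Lambda_1^p+s^\sigma .
\]
Since $\|\nabla\psi_s\|_{L^\infty}\lesssim s^{-1}\|\psi_s\|_{L^\infty}$, we get
$|\psi(y)-\psi(y')|\prec\Lambda_1^p+(1+|y-y'|)^\sigma$ simultaneously for all $y,y'$. Take $y'=T(y)$ and use
$\sigma<p$ to conclude that $R_*\prec\Lambda_1$. As $2p+d-3>1$, finitely many repetitions make $b$ as small as we
wish. This proves the theorem for plain samples.

Finally, apply \eqref{eq:insert} with $s=1$ to multiples of the translates of $\varphi-L^{-d}$. The extra sites
change $\bar\psi$, and hence $\psi$, by $\prec1$ uniformly. So both conclusions persist.
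\end{proof}

\section{Quantitative stability and the local limit}\label{sec:stability}
Theorem~\ref{thm:edges} loses a factor $L^\eps$. We remove this loss from local quantities by comparing tori of
different sizes. In this section every sample is translated by an independent uniform vector, so that it is
stationary. Let $\omega$ be the Poisson process of unit intensity on $\R^d$ with independent exponential masses, and
let $\ell=L^{3/4}$. By Poisson approximation, the restrictions to $B_{10\ell}$ of $\omega$ and of a sample with size in
$[L,2L]$ are at total variation distance $\lesssim(\ell/L)^d\le L^{-1/2}$.

\begin{proposition}\label{prop:stability}
There is $\gamma>0$ with the following property. If two samples with sizes in $[L,2L]$ are coupled so that they agree
in $B_{2\ell}$ with probability $1-O(L^{-1/2})$, then
\[
 \E\fint_{B_\ell}|\nabla\psi-\nabla\psi'|\lesssim L^{-\gamma}.
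\]
\end{proposition}
\begin{proof}
Since $|\nabla\psi|\le\delta^{p-1}$ has bounded second moment, we may discard events of polynomially small
probability. Fix a small $\eps$. We assume that the samples agree in $B_{2\ell}$, and that both satisfy
$R_*,N_*\le L^\eps$, $|\psi|\le L^{1/2+\eps}$ and $|\varrho-1|\le1/L$. By Markov's inequality we may also assume that
the sum of $|x_i-x_j|^{-1}$ over pairs in $B_{2\ell}$ at distance at most $2L^\eps$ is at most $\ell^dL^{1/50}$.

Define the duality gap $\Gamma(y)=|y-T'(y)|^p-w(T'(y))-\psi(y)\ge0$, and define $\Gamma'$ symmetrically. With
$v=w-w'$ we have $\Gamma+\Gamma'=v\circ T-v\circ T'$. Let $\eta$ be a cutoff between $B_\ell$ and $B_{3\ell/2}$. Since
$w_i=-\psi(x_i)$ and $\varrho|V_i|=\varrho'|V_i'|$,
\[
 \int_{B_\ell}\Gamma\le\sum_iv_i\Big(\int_{V_i}\eta-\int_{V_i'}\eta\Big)
 \lesssim\ell^{d-1}L^{1/2+2\eps}\le\ell^dL^{-1/5}.
\]
So $\{\Gamma>L^{-1/10}\}$ fills a fraction $\lesssim L^{-1/10}$ of $B_\ell$. By Lemma~\ref{lem:geometry}(3), the set
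$\{T\ne T',\ \Gamma\le L^{-1/10}\}$ fills a fraction $\lesssim L^{-1/10+1/50+C\eps}$. The gradients agree where $T=T'$,
and Cauchy--Schwarz concludes the proof.
\end{proof}

Stationary optimal couplings of the Lebesgue and Poisson measures were constructed in \cite{HS}. We need a version
with a rate.

\begin{proposition}\label{prop:limit}
There is a diagram with sites $\omega$, with potential $\psi_\infty$ defined up to a constant, whose cell volumes are
the masses of $\omega$. It is a function of $\omega$ that commutes with translations and with the symmetries of the
cube. For some $\gamma>0$ it has the following properties.
\begin{enumerate}
\item Every sample can be coupled with $\omega$ so that they agree in $B_\ell$ with probability $1-O(L^{-1/2})$, and
$\E|\nabla\psi(y)-\nabla\psi_\infty(y)|\lesssim L^{-\gamma}$ for $|y|\le\ell/2$.
\item $\P(\osc_{B_R}\psi\ge\eta R^p)\le C_{\eta,k}R^{-k}$ for all $\eta,k,R>0$, uniformly over samples. The same
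holds for $\psi_\infty$.
\item Given the sample, consider the law of the sites, masses and potential increments seen from a uniform point of
$\T_L$. It converges weakly, in probability, to the corresponding law for $\omega$.
\item $L^{-d}\,\E F\to\beta:=\E|T_\infty(0)|^p\in(0,\infty)$.
\end{enumerate}
\end{proposition}
\begin{proof}
For dyadic $L$, take the sample of $L^d$ single points. Let $b_L$ be the conditional expectation of $\nabla\psi(0)$ given
the configuration in $B_{3\ell}$. We view $b_L$ as a function of that configuration, with $|b_L|\le\delta(0)^{p-1}$.
Write $b_L(y)$ for its value on the configuration seen from $y$. If $y\in B_\ell$, then $B(y,3\ell)\supset B_{2\ell}$, so
\[
 \E|\nabla\psi(y)-b_L(y)|\le2\,\E|\nabla\psi(y)-\nabla\psi'(y)|,
\]
where $\psi'$ comes from a conditionally independent copy given the configuration in $B_{2\ell}$. Average over $y$ and
use Proposition~\ref{prop:stability} to get $\E|\nabla\psi(0)-b_L|\lesssim L^{-\gamma}$. By coupling in $B_{10\ell}$ and
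using the proposition again, the same bound holds for every sample with size in $[L,2L]$.

It follows that $\E|b_L(\omega)-b_{2L}(\omega)|\lesssim L^{-\gamma}$. Define $\nabla\psi_\infty(y)$ as the limit of
$b_L(y)$ evaluated on $\omega$. Then (1) and the symmetries hold. The potentials are uniformly H\"older continuous, so
$\psi-\psi(0)$ converges locally uniformly in probability. In particular the limit field is a gradient.

For (2), fix a small $\eps$. If $R\ge L^\eps$, use Theorem~\ref{thm:edges}. Otherwise use (1) twice to compare $\psi$ with
the potential $\psi'$ of a sample of size $R^{1/\eps}$. By Theorem~\ref{thm:edges}, $\osc_{B_R}\psi'\le\eta R^p/2$ except
with probability $C_{\eps,\eta,k}R^{-k}$. By the H\"older bound and the Poincar\'e inequality,
$\osc_{B_R}(\psi-\psi')\ge\eta R^p/2$ forces $\fint_{B_R}|\nabla\psi-\nabla\psi'|\ge c_\eta R^{p-1}$. This has probability
at most $C_\eta R^{1-\gamma/\eps}$, which proves (2). The argument for $\psi_\infty$ is the same.

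On a cell of radius $R$ the potential oscillates by $R^p$. So (2), summed over dyadic radii, bounds all moments of the
largest radius of a cell meeting a given ball. We can therefore pass to the limit in the formula
$\psi=\min_i(c_i+\psi(x_i))$ and, since ties are negligible, in the cell volumes and in $T(0)$. This gives the limit
diagram and (4).

For (3), we may replace $\nabla\psi$ by $b_{L_0}$, with $L_0$ fixed and large. Spatial averages of bounded local functions
of the configuration obey the law of large numbers. Indeed, the configurations seen from two independent uniform points
converge locally in total variation to independent copies of $\omega$.
\end{proof}

Fix an integer $k_0$, to be chosen large. Let $H(y)$ be the smallest dyadic $r\ge100$ such that:
\begin{itemize}
\item every cell meeting $B(y,r)$ has radius at most $r/(10k_0)$;
\item $B(y,r)$ contains at most $r^{d+1}$ sites;
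\item fewer than $k_0$ of these sites have $|V_i|\le r^{-d-1}$.
\end{itemize}
On $\T_L$ we set $H(y)=L$ if there is no such $r\le L/10$. For samples and for $\omega$,
\begin{equation}\label{eq:H}
 \P\big(\sup\nolimits_{B_1}H>r\big)\le C_{k_0}\,r^{2^d-k_0}.
\end{equation}
Indeed, the first two conditions fail with probability smaller than any power of $r$, by (2) and by binomial tails. If
the third fails and $\varrho\le2$, then at least $k_0-2^d$ distinct groups have a point in $B_{2r}$ and mass at most
$2r^{-d-1}$. The expected number of such groups is $O(1/r)$.

\section{Large-scale behavior of the Green function}\label{sec:green}
Let $\alpha=d-\frac74$. For a site at $Lx$, with $x\in\T$, let $\hat G_x$ be $L^{d-2}$ times its Green function.

\begin{theorem}\label{thm:green}
There is $\kappa\in(0,\infty)$ such that the following hold for samples with an extra site of mass $s$ at $Lx$.
\begin{enumerate}
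\item The norm of $\varrho^{-1}\hat G_x(L\,\cdot)-\kappa g(\cdot-x)$ in $L^2(\P;L^1(\T))$ is $\lesssim1+s^{-1/2}$. For fixed
$x,s$ it tends to zero as $L\to\infty$. If $d=3$, the same holds in $L^2(\P;L^2(\T))$.
\item If there is another extra site of mass $t$ at $Ly$, then
\[
 \|\varrho^{-1}\hat G_x(Ly)-\kappa g(x-y)\|_{L^2(\P)}\lesssim(1+s^{-1/2})(1+t^{-1/2})|x-y|^{-\alpha}.
\]
For fixed $x,y,s,t$ the left side tends to zero.
\end{enumerate}
The limits hold along every sequence of such samples.
\end{theorem}

The tools are Moser iteration under moment conditions, as in \cite{ADS}, and harmonic functions with stationary
gradients, as in \cite{PV}. We have to adapt them because cells can be arbitrarily small, and because the network on
$\T_L$ is only approximately a piece of the limit network.

Let $\chi=1+2/\alpha$, which is less than $d/(d-2)$. Fix exponents with $2<q_0$ and $\chi q_0<q_1<q_2<2d/(d-2)$. Let $q_-<2$
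have Sobolev conjugate $q_2$. In this section the norms $\|\cdot\|_q$ refer to the normalized measure on $\T_L$, and
\[
 K=\|H\|_q,\qquad \|u\|_*^2=L^{2-d}\cE(u)+\|u\|_1^2,\qquad D(x,r)=B(Lx,Lr).
\]
A diagram is \emph{good} if $H\le L^{\eps_0}$ everywhere. The exponents in the powers $H^C$ and $K^C$ below do not depend on
$q$, $\eps_0$ or $k_0$. We take $q$ large and $\eps_0$ small compared with them. Then, using \eqref{eq:H}, we take $k_0$ so
large that $\E K^q\lesssim1$ and that a sample is good with probability $1-O(L^{-10d})$.

By Lemma~\ref{lem:poincare} and H\"older's inequality,
\begin{equation}\label{eq:sobolev}
 L\|\nabla\bar u\|_{q_-}+L\|u-\bar u\|_1\lesssim K^C\big(L^{2-d}\cE(u)\big)^{1/2},\qquad
 \|\bar u\|_{q_2}\lesssim K^C\|u\|_* .
\end{equation}
In particular, if $K$ and $\|u_L\|_*$ stay bounded as $L\to\infty$, then $u_L(L\,\cdot)$ is precompact in $L^1(\T)$.

For $v\ge0$, let $v^\sharp(y)$ be the maximum of $v$ over the cells meeting $B(y,1)$ and the cells adjacent to them. For a
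cutoff $\eta$ we write $\eta_i=\eta(x_i)$. We will use the identity
\begin{equation}\label{eq:caccioppoli}
 \cE(\eta v)=\int\eta^2v\,\cL v+\sum_{\{i,j\}}a_{ij}v_iv_j(\eta_i-\eta_j)^2 .
\end{equation}
By \eqref{eq:upper}, the last sum is $\lesssim\|\nabla\eta\|_\infty^2\int H^C(|v|^\sharp)^2$, where the integral is over the
points within distance $1$ of the support of $\eta$.

\begin{lemma}\label{lem:local}
Let $H=H(y)$. Suppose that $v\ge0$ and $\cL v\le\lambda v$ at the sites in $B(y,H)$, with $0\le\lambda\le cH^{-C}$. Then
$v^\sharp(y)\le2H^{d+1}\int_{B(y,H)}\bar v$.
\end{lemma}
\begin{proof}
Let $v_i=v^\sharp(y)>0$, and let $S$ be the connected component of $i$ in $\{v>v_i/2\}$. Any connected set of at most $k_0$
cells containing $V_i$ lies in $B(y,H/2)$. If $S$ has at least $k_0$ elements, one of its cells in that ball has volume
greater than $H^{-d-1}$, and we are done.

Otherwise let $v_*=\max_Sv$. There is an interval $(t,t')\subset[v_*/2,v_*]$ of length at least $v_*/(2k_0)$ that contains no
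value of $v$ on $S$. Let $u$ be the indicator of $S\cap\{v\ge t'\}$. Summing the inequality for $v$ over this set gives
$\cE(u)\le2k_0\lambda\int u^2$. But $u$ is supported in $B(y,H/2)$, so Lemma~\ref{lem:poincare} gives
$\int u^2\lesssim H^C\cE(u)$. This contradicts the bound on $\lambda$.
\end{proof}

\begin{lemma}\label{lem:moser}
Let $r_0=L^{-1+1/(4d)}$ and $r_0\le r\le1/100$. In a good diagram, if $L^2\cL u\le A$ at the sites in $D(x,4r)$, with $A\ge0$,
then
\[
 \sup_{D(x,r)}u\lesssim K^C\big(r^{-\alpha/2}\|\overline{u_+}\,\one_{D(x,4r)}\|_{q_1}+rA\big).
\]
\end{lemma}
\begin{proof}
Suppose that $v\ge0$ and $\cL v\le(L\tau)^{-2}v$ in $D(x,\rho+\tau)$, with $L\tau\ge L^{1/(5d)}$. Let $\eta$ be a cutoff between
the radii $\rho+\tau/3$ and $\rho+2\tau/3$. By Lemma~\ref{lem:local}, $v^\sharp$ is bounded on $D(x,\rho)$ by $CH^C$ times the
maximal function of $\overline{\eta v}$. Using H\"older's inequality, the maximal theorem, \eqref{eq:sobolev} and
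\eqref{eq:caccioppoli}, we obtain
\begin{equation}\label{eq:reverse}
 \|v^\sharp\one_{D(x,\rho)}\|_{\chi q_0}\lesssim K^C\|\overline{\eta v}\|_{q_1}\lesssim K^C\|\eta v\|_*
 \lesssim K^C\tau^{-1}\|v^\sharp\one_{D(x,\rho+\tau)}\|_{q_0}.
\end{equation}
Now let $v=u_++r^2A$. By convexity, $\cL(v^b)\le b(Lr)^{-2}v^b$ for $b\ge1$. Apply \eqref{eq:reverse} to $v^{\chi^j}$ with
$\tau=cr\chi^{-j/2}$, for $j=1,\dots,J$, where $\chi^J\asymp\log L$. Since $\sum_{j\ge1}\chi^{-j}=\alpha/2$, this yields
\[
 \|v^\sharp\one_{D(x,2r)}\|_{q_0\chi^{J+1}}\lesssim K^Cr^{-\alpha/2}\|v^\sharp\one_{D(x,3r)}\|_{\chi q_0}
 \lesssim K^Cr^{-\alpha/2}\|\bar v\,\one_{D(x,4r)}\|_{q_1}.
\]
The left side is at least $c\sup_{D(x,r)}v$, because $v^\sharp\ge v(y)$ on $B(y,1)$ and the exponent is of order $\log L$. The
constant $r^2A$ contributes $\lesssim K^Cr^{2-\alpha/2+d/q_1}A\le K^CrA$.
\end{proof}

\begin{lemma}\label{lem:bound}
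In a good diagram, let $Lx$ be a site and let $r_0\le r\le1/100$. At the sites outside $D(x,4r)$, the function $\hat G_x$ agrees
with a function $h$ such that $\|h\|_*\lesssim K^Cr^{-\alpha/2}$. Moreover,
\[
 |\hat G_x(Ly)|\lesssim K^C|x-y|^{-\alpha}\qquad\text{for }|x-y|\ge Cr_0 .
\]
\end{lemma}
\begin{proof}
Let $|f|\le1$, and let $u$ be the mean-zero solution of $L^2\cL u=f-\fint f$. By \eqref{eq:sobolev}, $\|u\|_*\lesssim K^C$. By
Lemma~\ref{lem:moser}, $|\fint f\hat G_x|=|u(Lx)|\lesssim K^C$. Hence $\|\hat G_x\|_1\lesssim K^C$.

Let $h$ equal $\hat G_x$ at the sites outside $D(x,4r)$ and be harmonic at the others. Then, by Lemma~\ref{lem:moser} and
\eqref{eq:sobolev},
\[
 L^{2-d}\cE(h)=L^{2-d}\cE(\hat G_x,h)=h(Lx)-\fint h\lesssim K^Cr^{-\alpha/2}\big(L^{2-d}\cE(h)\big)^{1/2}.
\]
Since $h=\hat G_x$ on half of the torus, the bound on $\|h\|_*$ follows. Finally take $r=c|x-y|$ and apply
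Lemma~\ref{lem:moser} to $\pm h$ near $Ly$, where $L^2\cL h=-1$.
\end{proof}

Call a deterministic sequence of good diagrams, with $L\to\infty$, \emph{typical} if $K$ stays bounded and the laws in
Proposition~\ref{prop:limit}(3) converge to the stated limit. Typical sequences exist, by that proposition and \eqref{eq:H}.

\begin{proposition}\label{prop:homogenization}
There is $\kappa\in(0,\infty)$ with the following property. Along any typical sequence, for any smooth $f$ on $\T$ with mean zero,
let $u_L$ be the mean-zero solution of $L^2\cL u_L=f(\cdot/L)$, the right side being averaged over cells. Then
$u_L(L\,\cdot)\to\kappa\,g*f$ in $L^1(\T)$.
\end{proposition}
\begin{proof}
For a function $U$ on the sites of a diagram, define its gradient and its current at the origin by
\[
 \mathsf P(U)=\nabla\bar U(0),\qquad \mathsf J(U)=\frac12\sum_{i,j}\varphi(x_i)a_{ij}(U_i-U_j)(x_i-x_j).
\]
By Lemma~\ref{lem:poincare} and \eqref{eq:upper}, both are $\lesssim H(0)^Ce_U(0)^{1/2}$, where
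\[
 e_U(z)=\cE_{B(z,3)}(U)+\sum_{x_i\in B(z,1)}\sum_ja_{ij}(U_i-U_j)^2 .
\]
In a stationary setting, the mean of each term of $e_U$ is a fixed multiple of the energy per unit volume.

\emph{Step 1: Ohm's law in the limit network.} Let $\mathcal W$ be the vector space of functions $W$ on the sites of $\omega$, modulo
constants, that depend on $\omega$ equivariantly under translations and satisfy $\cL W=0$ and $\E e_W(0)<\infty$. We claim that
$\E\mathsf P(W)=0$ forces $W$ to be constant.

The field $\nabla\bar W$ is stationary, ergodic, centered, and has a moment of order $q_-$. By the ergodic theorem and Rellich's
theorem, almost surely $R^{-1}(\bar W(R\,\cdot)-k_R)\to0$ in $L^{q_1}(B_3)$ for suitable constants $k_R$. The function $v=|W-k_R|$ is
subharmonic, and Lemma~\ref{lem:poincare} gives $\bar v\le|\bar W-k_R|+CH^Ce_W^{1/2}$. By \eqref{eq:H},
$\sup_{B_{3R}}H^C=o(R)$ almost surely. Apply \eqref{eq:caccioppoli} to $W-k_R$, with a cutoff between $B_R$ and $B_{2R}$, and then
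Lemma~\ref{lem:local}. With $\mathsf M$ the maximal operator, this gives
\[
 \cE_{B_{R/2}}(W)\lesssim R^{-2}\int_{B_{3R}}H^C\,\mathsf M(\bar v\one_{B_{3R}})^2=o(R^d).
\]
Here the first part of $\bar v$ is treated with H\"older's inequality and the maximal theorem in $L^{q_1}$. The second is treated with
the bound on $\sup H^C$ and the maximal theorem in $L^2$. So $W$ has zero mean energy, which proves the claim.

Thus $\E\mathsf J(W)$ is a linear function of $\E\mathsf P(W)$, defined on a subspace of $\R^d$. By the symmetries of the cube, this
subspace is $\{0\}$ or $\R^d$, and there is a number $\bar a$ such that
\begin{equation}\label{eq:ohm}
 \E\mathsf J(W)=\bar a\,\E\mathsf P(W)\qquad\text{for all }W\in\mathcal W .
\end{equation}

\emph{Step 2: passage to the limit.} We have $\|u_L\|_*=O(1)$. Along a subsequence, $u_L(L\,\cdot)\to u$ in $L^1$ and
$\bar u_L(L\,\cdot)\rightharpoonup u$ in $W^{1,q_-}$. Let $y$ be uniform on $\T$. On the diagram seen from $Ly$, consider
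\[
 U_L(z)=L\big(u_L(Ly+z)-\bar u_L(Ly)\big).
\]
The mean of $e_{U_L}$ is bounded, and $|\cL U_L|\le\|f\|_\infty/L$. By Lemma~\ref{lem:poincare}, the local $L^2$ norms of $U_L$ are
tight. The limit cells have positive volume, so the values of $U_L$ at the sites are tight too.

Take a subsequential limit $(y,\omega,U)$ in law. The conductances converge, so $\cL U=0$, and $\E e_U(0)<\infty$ by Fatou's lemma. The
joint law of $y$, $\omega$ and the increments of $U$ is invariant under translations of the last two. The variables $\mathsf P(U_L)$ and
$\mathsf J(U_L)$ are uniformly integrable. Hence, for smooth $\zeta$ on $\T$,
\[
 \E[\zeta(y)\mathsf P(U)]=\int\zeta\nabla u,\qquad \E[\nabla\zeta(y)\cdot\mathsf J(U)]=\int\zeta f .
\]
The second identity comes from testing the equation with $\zeta(x_i/L)$ and expanding $\zeta$ to first order.

The increments of $W=\E[\zeta(y)U\mid\omega]$ define an element of $\mathcal W$. So \eqref{eq:ohm} gives
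$\E[\mathsf J(U)\mid y]=\bar a\nabla u(y)$, and therefore $-\bar a\Delta u=f$. Taking $f\ne0$ shows that $\bar a\ne0$. Since
$\int fu=\lim L^{2-d}\cE(u_L)\ge0$, we have $\bar a>0$. Set $\kappa=1/\bar a$. The limit $u=\kappa g*f$ does not depend on the
subsequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:green}]
First consider a typical sequence. Suppose that $\|v_L\|_*$ is bounded, that $|L^2\cL v_L|$ is bounded in $D(z,\rho)$ for some fixed
$\rho>0$, and that $v_L(L\,\cdot)$ converges in $L^1(B(z,\rho))$ to a continuous $v$. We claim that $v_L(Lz)\to v(z)$. Apply
Lemma~\ref{lem:moser} to $v_L-\sup_{B(z,5r)}v$, with $r$ small. The norm on the right side tends to zero, by interpolation between $L^1$
and $L^{q_2}$. Letting $r\to0$, and arguing in the same way for $-v_L$, proves the claim.

Applied to the functions of Proposition~\ref{prop:homogenization}, the claim gives
$\int f\,\hat G_x(L\,\cdot)=u_L(Lx)\to\kappa\,g*f(x)$. So $\hat G_x(L\,\cdot)\to\kappa g(\cdot-x)$ as distributions. By
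Lemma~\ref{lem:bound} and compactness, the convergence holds in $L^1_{\rm loc}(\T\setminus\{x\})$. Applied to the functions $h$ of that
lemma, the claim now gives $\hat G_x(Ly)\to\kappa g(x-y)$ for $y\ne x$.

For random samples this convergence holds in probability. Otherwise, since $K$ is tight and Proposition~\ref{prop:limit}(3) holds, we could
select a typical sequence of realizations along which it fails. On the event that the diagram is good, and for $|x-y|\ge Cr_0$,
Lemma~\ref{lem:bound} provides the required bounds and uniform integrability. Note that $\alpha<d$, that $2\alpha<3$ when $d=3$, and that
$1/\varrho\to1$ in every $L^k(\P)$.

It remains to treat the region near the pole and the bad event. By \eqref{eq:P3}, the unnormalized Green function has energy
$\prec1+s^{-1}$. By \eqref{eq:P2} and \eqref{eq:P3},
\[
 \int_A\hat G_x^2\prec L^{2d-4}(1+|A|)(1+s^{-1}),\qquad |\hat G_x(Ly)|\prec L^{d-2}(1+s^{-1/2})(1+t^{-1/2}),
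\]
the second bound being in case (2). Thus the bad event, of probability $O(L^{-10d})$, is negligible. The ball $A=D(x,Cr_0)$ has volume
$\asymp L^{1/4}$, so it is negligible in (1). In (2), if $|x-y|\le Cr_0$, then $|x-y|^{-\alpha}\gtrsim L^{d-2+7/(16d)}$, and the bound
follows.
\end{proof}

\section{Cost and potential in the random matching problem}\label{sec:matching}
Below, the extra sites have exponential masses. The event that one of them exceeds $\log^2L$ has probability smaller than any power of $L$,
and all quantities involved have polynomially bounded moments. We ignore this event. The bounds in Theorem~\ref{thm:green} then allow
dominated convergence in the positions and masses of the extra sites.

\begin{proof}[Proof of Theorem~\ref{thm:mean}]
Let $e_n=n^{p/d-1}\E M_n$. By Proposition~\ref{prop:xu}, $ne_n$ is the mean of $F$ for $n$ single points on the torus of volume $n$. So
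$e_n\to\beta$ by Proposition~\ref{prop:limit}(4).

Let $n'=2^dn=L^d$. Let $F_j$ be the mean of $F$ for $j$ orbits and $2^d(n-j)$ single points on $\T_L$. Then $F_0=n'e_{n'}$. A configuration
made only of orbits is the lift of a configuration on $\T_{L/2}$, and costs $2^d$ times as much. Hence $F_n=n'e_n$.

Both $F_{j+1}$ and $F_j$ are obtained by adding $2^d$ atoms $\nu_a=m_a\delta_{Lz_a}$ to one plain sample $\mu$. For $F_{j+1}$ the atoms form an
orbit, and for $F_j$ they are independent. In either case,
\begin{align*}
 F\Big(\mu+\sum_a\nu_a\Big)=F(\mu)&+\sum_a\big(F(\mu+\nu_a)-F(\mu)\big)\\
 &+\sum_{a<b}\int_0^{m_a}\!\!\int_0^{m_b}\partial_s\partial_t
 F\Big(\mu+\sum_{a'<a}\nu_{a'}+s\delta_{Lz_a}+t\delta_{Lz_b}\Big)dt\,ds .
\end{align*}
The terms on the first line of the right side have the same mean in the two cases. By \eqref{eq:derivatives} and
Theorem~\ref{thm:green}(2), the mean of the second line is
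\[
 L^{2-d}\Big(\kappa\sum_{a<b}\E[m_am_b\,g(z_a-z_b)]+o(1)\Big),
\]
uniformly in $j$. For independent atoms the sum vanishes, because $\int g=0$. For an orbit, $\E[m_am_b]=2$. Comparing Laplacians and means
shows that
\[
 \sum_{z\in\{0,1/2\}^d}g(x+z)=2^{d-2}g(2x).
\]
Letting $x\to0$ gives $\sum_{z\ne0}g(z)=(2^{d-2}-1)\rob$. Therefore
\[
 F_{j+1}-F_j=2^dL^{2-d}\big(\kappa(2^{d-2}-1)\rob+o(1)\big).
\]
Sum over $j<n$ and divide by $n'$. Since $L^{2-d}=(n')^{2/d-1}=2^{2-d}n^{2/d-1}$, we obtain
\[
 e_n-e_{n'}=\kappa\rob\big(n^{2/d-1}-(n')^{2/d-1}\big)+o(n^{2/d-1}).
\]
Adding this relation along $n,2^dn,4^dn,\dots$ gives $e_n=\beta+\kappa\rob n^{2/d-1}+o(n^{2/d-1})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:potential}]
Let $L^d=n$ and $\Psi=L^{d-2+p}\Psi_n$. We may assume that $\int\phi=0$. Set $v=\kappa\,g*\phi$ and
\[
 Z=\int\phi\Psi,\qquad Z'=\kappa\int\phi f_n=\sum_{j<n}v(Y_j)-\sum_{i\le n}v(X_i).
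\]
Up to scaling and an additive constant, $\Psi_n$ is $\min_i(c_i+D_i)$, in the notation of Proposition~\ref{prop:xu}. So, jointly with the $X_i$,
the function $\Psi$ has the law of $L^{d-2}\psi(L\,\cdot)$, where $\psi$ is the potential of $\sum m_i\delta_{LX_i}$.

In this representation let $Z^{(1)}$ be the value of $Z$ after deleting the first site. By \eqref{eq:derivatives},
Theorem~\ref{thm:green}(1) and Minkowski's inequality,
\[
 Z-Z^{(1)}=-m_1v(X_1)+o(1)\qquad\text{in }L^2(\P).
\]
By translation invariance $\E Z=0$. The Efron--Stein inequality, and the independence of $Z^{(1)}$ and $X_1$, give
\[
 \E Z^2\le2n\|v\|_{L^2}^2+o(n),\qquad \E[Zv(X_1)]=-\|v\|_{L^2}^2+o(1).
\]

For the other sample, use Proposition~\ref{prop:xu} with the roles of the samples exchanged:
\[
 \E[Zv(Y_1)]=L^{d-2+p}\,\E[M_n\phi(Y_n)v(Y_1)]
 =L^{d-2}\,\E\Big[F\Big(\sum_jm_j\delta_{LY_j}\Big)\phi(Y_n)v(Y_1)\Big].
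\]
Both $\phi$ and $v$ have mean zero. So we may replace $F$ by its mixed second difference under deletion of the sites $1$ and $n$. By
Theorem~\ref{thm:green}(2), the limit is $\kappa\iint g(y-y')\phi(y)v(y')=\|v\|_{L^2}^2$.

We have shown that $\E[ZZ']=2n\|v\|_{L^2}^2+o(n)$. Also $\E(Z')^2=(2n-1)\|v\|_{L^2}^2$. Expanding the square gives $\E(Z-Z')^2=o(n)$.

If $d=3$, the same Efron--Stein argument in $L^2(\T)$ gives $\E\|\Psi\|_{L^2}^2\le2n\kappa^2\|g\|_{L^2}^2+o(n)$. By the first part, the Fourier
mode $k$ of $\Psi$ has second moment $2n\kappa^2\hat g(k)^2+o(n)$. So the modes outside a large finite set contribute an arbitrarily small
multiple of $n$, for both $\Psi$ and $f_n$. This proves the second claim.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:law}]
As a function of $Y_n$, the variable $Q_n$ equals $f_n(Y_n)$ plus a constant. So the variance of $n^{(1+p)/3}M_n-\kappa Q_n$ in $Y_n$ alone is
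$\|n^{(1+p)/3}\Psi_n-\kappa f_n\|_{L^2}^2$, which has mean $o(n)$. By symmetry the same holds for each of the $2n$ points. By the Efron--Stein
inequality the total variance is $o(n^2)$. Since $\E Q_n=0$, this is the first claim.

Finally, let $S_k=\sum_j(e^{2\pi ik\cdot X_j}-e^{2\pi ik\cdot Y_j})$. Then
\[
 \frac{Q_n}n=\sum_{k\ne0}\frac1{4\pi^2|k|^2}\Big(\frac{|S_k|^2}{2n}-1\Big).
\]
The terms are centered, and orthogonal for distinct pairs $\pm k$. As $\sum|k|^{-4}<\infty$ in dimension three, the series converges in $L^2$
uniformly in $n$. The central limit theorem, applied to finitely many $S_k$, gives the stated law.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AS} S. Aida and D. Stroock, \emph{Moment estimates derived from Poincar\'e and logarithmic Sobolev
inequalities}, Math. Res. Lett. 1 (1994).
\bibitem{AGT} L. Ambrosio, F. Glaudo and D. Trevisan, \emph{On the optimal map in the 2-dimensional random matching
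problem}, Discrete Contin. Dyn. Syst. 39 (2019).
\bibitem{AST} L. Ambrosio, F. Stra and D. Trevisan, \emph{A PDE approach to a 2-dimensional matching problem},
Probab. Theory Related Fields 173 (2019).
\bibitem{ADS} S. Andres, J.-D. Deuschel and M. Slowik, \emph{Invariance principle for the random conductance model in
a degenerate ergodic environment}, Ann. Probab. 43 (2015).
\bibitem{AGGT} V. Armegioiu, M. Goldman, F. Grotto and D. Trevisan, \emph{Exact asymptotics for the 2D Euclidean random
matching problem}, arXiv:2609.08717.
\bibitem{BB} F. Barthe and C. Bordenave, \emph{Combinatorial optimization over two random point sets}, S\'eminaire de
Probabilit\'es XLV, Springer, 2013.
\bibitem{BM} J. Boutet de Monvel and O. Martin, \emph{Almost sure convergence of the minimum bipartite matching
functional in Euclidean space}, Combinatorica 22 (2002).
\bibitem{CLPS} S. Caracciolo, C. Lucibello, G. Parisi and G. Sicuro, \emph{Scaling hypothesis for the Euclidean
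bipartite matching problem}, Phys. Rev. E 90 (2014).
\bibitem{DM} A. Delalande and Q. M\'erigot, \emph{Quantitative stability of optimal transport maps under variations of
the target measure}, Duke Math. J. 172 (2023).
\bibitem{DY} V. Dobri\'c and J. E. Yukich, \emph{Asymptotics for transportation cost in high dimensions}, J. Theoret.
Probab. 8 (1995).
\bibitem{Feng} S. Feng, \emph{Fluctuations of the quadratic matching cost on the flat torus: dimensions five and
higher}, arXiv:2610.14304.
\bibitem{FM} S. Feng and G. Mordant, \emph{Fluctuations of the quadratic matching cost on the flat torus: dimensions
two, three and four}, arXiv:2609.26597.
\bibitem{GH} M. Goldman and M. Huesmann, \emph{A fluctuation result for the displacement in the optimal matching
problem}, Ann. Probab. 50 (2022).
\bibitem{GKT} M. Goldman, L. Koch and D. Trevisan, \emph{Large-scale regularity theory for optimal $p$-transport maps
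and application to concentration in the matching problem}, arXiv:2611.25660.
\bibitem{GT} M. Goldman and D. Trevisan, \emph{Convergence of asymptotic costs for random Euclidean matching problems},
Probab. Math. Phys. 2 (2021).
\bibitem{HS} M. Huesmann and K.-T. Sturm, \emph{Optimal transport from Lebesgue to Poisson}, Ann. Probab. 41 (2013).
\bibitem{KMT} J. Kitagawa, Q. M\'erigot and B. Thibert, \emph{Convergence of a Newton algorithm for semi-discrete
optimal transport}, J. Eur. Math. Soc. 21 (2019).
\bibitem{PV} G. Papanicolaou and S. R. S. Varadhan, \emph{Boundary value problems with rapidly oscillating random
coefficients}, in Random Fields (Esztergom, 1979), North-Holland, 1981.
\bibitem{Xu} Y. Xu, \emph{Random matching between distinct distributions in two dimensions}, arXiv:2610.40509.
\end{thebibliography}

\end{document}
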